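\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[hidelinks]{hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Qtr{{\mathbb Q^{\operatorname{tr}}}}
\def\Ztr{{\mathbb Z^{\operatorname{tr}}}}
\def\Qab{{\mathbb Q^{\operatorname{ab}}}}
\def\Zab{{\mathbb Z^{\operatorname{ab}}}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\bz{{\mathbf z}}
\def\bw{{\mathbf w}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Real}{Real}
\DeclareMathOperator{\Sq}{Sq}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
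\newtheorem{remark}[theorem]{Remark}

\title{Diophantine definability via heights and a Fibonacci recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\ZZ$ is both existentially and universally definable in the ring of integers of every finite extension of $\Qab$. In fact, a subset of such a ring is Diophantine if and only if it is listable and stable under an open subgroup of $\Gal(\Qbar/\QQ)$. The same holds for the maximal abelian extension of a totally real number field, and for every finite extension of the field $\Qtr$ of totally real numbers. Inside $\Qtr(i)$, one existential formula and one universal formula define $\ZZ$ in all rings of algebraic integers. The main ingredients are a height inequality for a recurrence of discrete Painlev\'e type, and Runge's method applied to a number together with its complex conjugate.
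\end{abstract}
\maketitle

\section{Introduction}

\subsection{A motivating example}
Write $\Qab$ for the field generated by all roots of unity and $\Zab$ for its ring of integers. Springer \cite{Springer26} recently showed that $\ZZ$ is first-order definable in $\Zab$. Mazur, Rubin and Shlapentokh \cite{MRS26} then did the same for the ring of integers of every abelian extension of $\QQ$. These definitions use both kinds of quantifier, so they do not decide Hilbert's tenth problem over $\Zab$.

We show that either kind of quantifier suffices by itself, that finite extensions of $\Qab$ are allowed, and that the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR61,Mat70} has a full analogue in these rings. A subset of $\Qbar^n$ is \emph{listable} if it is computably enumerable. A subset of $A^n$ is \emph{Diophantine} over a ring $A$ if it is a coordinate projection of the set of zeros in $A$ of a polynomial with coefficients in $A$.

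\begin{theorem}\label{thm:main}
Let $L$ be a finite extension of $\Qab$.
\begin{enumerate}[(a)]
\item $\ZZ$ is defined in $\OO_L$ by an existential formula and also by a universal formula, both without parameters. Thus, Hilbert's tenth problem over $\OO_L$ is unsolvable.
\item A subset of $\OO_L^n$ is Diophantine if and only if it is listable and stable under an open subgroup of $\Gal(\Qbar/\QQ)$.
\end{enumerate}
\end{theorem}

This is a special case of two general theorems, which we describe next.

\subsection{Defining the integers existentially}
Let $\Qtr$ be the field of all totally real numbers, with ring of integers $\Ztr$, and let $i=\sqrt{-1}$. We consider rings $A$ of algebraic integers, not necessarily maximal, whose fraction field $L$ satisfies one of the following.
\begin{enumerate}[(I)]
\item $L\subseteq\Qtr(i)$.
\item $L$ lies in a finite extension $M$ of $\Qtr$, and $\sqrt n\in L$ for every positive integer $n$.
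\end{enumerate}
Condition (II) holds for all finite extensions of $\Qab$ and of $\Qtr$. It also holds for the maximal abelian extension $K^{\operatorname{ab}}$ of a totally real number field $K$, because the complex conjugations in $\Gal(K^{\operatorname{ab}}/K)$ generate a finite group with totally real fixed field.

\begin{theorem}[Theorem~\ref{thm:Z}]\label{thm:Z_intro}
If $A$ satisfies (I) or (II), then $\ZZ$ is defined in $A$ by a parameter-free existential formula. One formula works for all rings satisfying (I). Under (II), the formula depends only on $M$.
\end{theorem}

For comparison, \cite[Thm.~1.3]{Springer26} gives a first-order definition in $\OO_L$ when $L\subseteq\Qtr(i)$ and infinitely many roots of unity of prime order have bounded degree over $L$. Case (I) removes the hypothesis on roots of unity and makes the definition existential. It also covers the rings in \cite[Thms.~1.4 and~1.5]{Springer26} and \cite{MRS26}, and the ring $\Ztr$, in which J.~Robinson \cite{Robinson62} gave a first-order definition of $\ZZ$. Case (II) goes outside $\Qtr(i)$.

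Existential definitions of $\ZZ$ are known in the rings of integers of totally real number fields by Denef \cite{Denef80}, and of all number fields by \cite{KP24,ABHS25}. In infinite degree, they have come from abelian varieties whose rank does not grow; see \cite{Shl09,MRS22}. That approach handles abelian fields with finitely many ramified primes. It cannot handle a large field in the sense of Pop, over which ranks are infinite \cite{FP10}. The field $\Qtr$ is large, and $\Qab$ is conjectured to be.

\subsection{Defining all listable sets}
Call a subset of $\Qbar^n$ \emph{Galois-stable} if it is stable under $\Gal(\Qbar/\QQ)$.

\begin{theorem}[Theorem~\ref{thm:listable}]\label{thm:listable_intro}
Let $S\subseteq\Qbar^n$ be listable and Galois-stable. If $A$ satisfies (I) or (II), then $S\cap A^n$ is defined in $A$ by a parameter-free existential formula. The formula depends only on $S$ under (I), and only on $S$ and $M$ under (II).
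\end{theorem}

Taking $S=\Qbar\setminus\ZZ$ gives the universal definition of $\ZZ$. Taking $S$ to be the set of roots of unity extends \cite[Thm.~1.2]{Springer26}. Taking $S=\Qtr$ removes the hypothesis of closure under square roots from \cite[Thm.~1.3]{Springer24}.

We do not know whether the square roots in (II) can be omitted. We also prove nothing about Hilbert's tenth problem over the field $\Qab$ itself.

\subsection{A recurrence of discrete Painlev\'e type}
The totally real case rests on the recurrences
\[
x_{n-1}+x_{n+1}=a_n\Big(\frac1{x_n-1}+\frac1{x_n}+\frac1{x_n+1}\Big),\qquad a_{n-1}+a_{n+1}=3a_n.
\]
If no $a_n$ vanishes, we show that the height of $x_0$ is at most $\frac{3+\sqrt5}{2}$ times the height of $x_1$, up to a controlled error. If the $a_n$ run down through Fibonacci numbers to $0$, then there are rational solutions violating this bound. A violation can be certified by an existential formula over $\Ztr$. This defines an infinite set of Fibonacci numbers, and congruences of the kind used in \cite{Mat70,Denef80} then define $\ZZ$.

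The mechanism is singularity confinement, due to Grammaticos, Ramani and Papageorgiou \cite{GRP91}. The principle that coefficients and degrees obey the same linear recurrence appears in \cite{RGWMK15}. Our local estimate and degree count are modeled on those of Al-Ghassani and Halburd \cite{AH15} and Halburd \cite{Halburd17}. The idea of an inequality with irrational slope that fails for countably many parameters comes from an example of Lesieutre \cite{Lesieutre14}. Height comparisons and canonical heights were used to prove undecidability over $\QQ$ by Garcia-Fritz, Pasten and Vidaux \cite{GPV23}.

\subsection{The method of Runge}
To leave the totally real case, we need an existentially definable set between $\ZZ$ and $\Ztr$. Under (I), units congruent to $1$ modulo $3$ provide one, following \cite{Springer24,Springer26}. Under (II), we use an auxiliary function in the manner of Runge \cite{Runge}. It shows that if enough square roots attached to $x$ lie in $M$, then the non-real conjugates of $x$ carry only a small part of its height. We then use a Pisot number to write equations for which the product formula forces the opposite, unless the solution is totally real.

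\section{Preliminaries}\label{sec:prelim}

Formulas are in the language $\{0,1,+,\cdot\}$ and have no parameters unless we say so. An existential formula which holds for a tuple in a ring also holds for it in every larger ring. A variable ranging over the fraction field abbreviates a pair consisting of a numerator and a nonzero denominator. We write $u\preceq v$ for the existential formula saying that $v-u$ is a sum of four squares. In $\ZZ$ it means $u\le v$, and in $\Ztr$ it implies $u\le v$ in every embedding.

The following standard lemma lets us pass from existential formulas to polynomials.

\begin{lemma}\label{lem:one_equation}
Let $M/\Qtr$ be finite. Every existential formula is equivalent, in all subrings of $\OO_M$, to one of the form $\exists\by\ P(\bx,\by)=0$ with $P$ a polynomial over $\ZZ$.
\end{lemma}
\begin{proof}
A nonzero algebraic integer $y$ divides a positive integer in $\ZZ[y]$. Hence, by the Chinese remainder theorem, $y\neq0$ is equivalent to $\exists a,b,c\ \ ya=(2b-1)(3c-1)$. A disjunction of equations is expressed by a product. For an odd prime $p>[M:\Qtr]$, the polynomial $X^p-2$ has no root in $\Qtr$, so it is irreducible over $\Qtr$ and has no root in $M$. Thus, $u=v=0$ is equivalent to $u^p-2v^p=0$.
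\end{proof}

Given an absolute value, put $\|\bx\|=\max(1,|x_1|,\dots,|x_n|)$. The height of $\bx\in\Qbar^n$ is
\[
h(\bx)=\sum_v d_v\log\|\bx\|_v,\qquad d_v=[K_v:\QQ_v]/[K:\QQ].
\]
Here $v$ runs over the places of a number field $K$ containing the coordinates, and $|\cdot|_v$ extends a standard absolute value of $\QQ$. Integrals $\int\cdots d\sigma$ are taken over the embeddings $\sigma:\Qbar\to\CC$ with respect to the Galois-invariant probability measure. In practice, they are averages over the embeddings of a sufficiently large number field. For $x\neq0$, put $\nu(x)=\int\log|\sigma x|\,d\sigma$.

We use the following facts; see \cite[Part~B]{HS00}. The height is Galois-invariant, and $h(x^k)=|k|h(x)$. If $\Phi\in\ZZ[X_1,\dots,X_n]$ is nonzero, has degree at most $e_j$ in $X_j$, and the absolute values of its coefficients sum to $\ell$, then
\begin{equation}\label{eq:poly}
h(\Phi(\bx))\le\sum_j e_jh(x_j)+\log\ell.
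\end{equation}
A morphism $\phi:\PP^1\to\PP^n$ of degree $e$ satisfies $h(\phi(t))=e\,h(t)+O(1)$. For $x\neq0$, we have Liouville's inequality
\begin{equation}\label{eq:liouville}
\int\log^+\frac1{|\sigma x|}\,d\sigma\le h(x).
\end{equation}
For a tuple of algebraic integers, $h(\bx)=\int\log\|\sigma\bx\|\,d\sigma$. Finally, if $x$ and $y$ are nonzero algebraic integers and $x\mid y$, then
\begin{equation}\label{eq:divides}
0\le\nu(x)\le\nu(y)\le h(y).
\end{equation}

We measure the common poles of two algebraic numbers by
\[
\delta(x,y):=h(x)+h(y)-h(x,y)=\sum_v d_v\log\min(\|x\|_v,\|y\|_v).
\]

\begin{lemma}\label{lem:sum}
For all $x,y\in\Qbar$, we have $h(x)+h(y)\le h(x+y)+2\delta(x,y)+\log2$.
\end{lemma}
\begin{proof}
At a given place, suppose without loss of generality that $|x|\ge|y|$. From $x=(x+y)-y$ we get $\|x\|\,\|y\|\le2\|x+y\|\,\|y\|^2$, and the factor $2$ can be dropped at a finite place. Take logarithms and sum.
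\end{proof}

\section{Heights and a Fibonacci recurrence}\label{sec:recurrence}

Throughout, let
\[
R(X)=\frac1{X-1}+\frac1X+\frac1{X+1},\qquad \varphi=\frac{1+\sqrt5}2,\qquad\lambda=\varphi^2=\varphi+1.
\]
Then $R$ has degree $3$ and $\lambda+\lambda^{-1}=3$. We study the recurrences
\begin{align}
a_{n-1}+a_{n+1}&=3a_n,\label{eq:a}\\
x_{n-1}+x_{n+1}&=a_nR(x_n).\label{eq:x}
\end{align}

\subsection{The height inequality}
The first lemma says that $x_2$ and $x_4$ have essentially no more common poles than $x_0$ and $x_2$.

\begin{lemma}\label{lem:local}
There is an absolute constant $c$ with the following property. Consider a field of characteristic $0$ with an absolute value which is either ultrametric or induced by an embedding in $\CC$. Let $a_1,a_2,a_3$ be nonzero elements with $a_1+a_3=3a_2$, and put
\[
W=\prod_{a\in(2,a_1,a_2,a_3)}\max(|a|,|a|^{-1}).
\]
Suppose that $x_0,\dots,x_3$ satisfy \eqref{eq:x} for $n=1,2$, with $x_1,x_2\notin\{0,\pm1\}$. Define $x_4$ by \eqref{eq:x} if $x_3\notin\{0,\pm1\}$, and set $\|x_4\|=\infty$ otherwise. Then
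\[
\min(\|x_2\|,\|x_4\|)\le W^c\min(\|x_0\|,\|x_2\|).
\]
\end{lemma}
\begin{proof}
In this proof, $O(r)$ denotes an element of absolute value at most $W^{c'}r$ for some absolute constant $c'$. Since $W\ge2$ in the archimedean case, this notation is compatible with addition. Put $B=\|x_0\|$, and let $c_0$ be an absolute constant which is large compared with the finitely many exponents $c'$ below. If $|x_2|\le W^{c_0}B$, then $\|x_2\|\le W^{c_0}\min(B,\|x_2\|)$ and we are done. So assume that
\[
\eta:=B/|x_2|<W^{-c_0}.
\]
Then each term $O(\eta)$ below has absolute value less than $W^{-1}$. In particular, $1+O(\eta)$ is nonzero, with inverse $1+O(\eta)$. It suffices to show that $x_3\notin\{0,\pm1\}$ and $x_4=O(B)$.

If $e\in\{0,\pm1\}$ is nearest to an element $x$, then the other two members of $\{0,\pm1\}$ are at distance at least $W^{-1}$ from $x$. Hence $R(x)=1/(x-e)+O(1)$ when $x\neq e$. Choose $e$ nearest to $x_1$. From $a_1R(x_1)=x_0+x_2$ we obtain $a_1/(x_1-e)=x_2(1+O(\eta))$, that is,
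\[
x_1-e=\frac{a_1}{x_2}(1+O(\eta)).
\]
Since $1/|x_2|\le\eta$, we also have $R(x_2)=(3+O(\eta))/x_2$. Therefore,
\[
x_3+e=a_2R(x_2)-(x_1-e)=\frac{3a_2-a_1+O(\eta)}{x_2}=\frac{a_3}{x_2}(1+O(\eta)).
\]
This gives $0<|x_3+e|<W^{-1}$. So $x_3\notin\{0,\pm1\}$, and $-e$ is the member of this set nearest to $x_3$. We conclude that
\[
x_4=\frac{a_3}{x_3+e}+O(1)-x_2=x_2(1+O(\eta))+O(1)-x_2=O(B).\qedhere
\]
\end{proof}

Call $(a_1,a_2,x_0,x_1,x_2,x_3)\in\Qbar^6$ \emph{admissible} if $x_1,x_2\notin\{0,\pm1\}$ and \eqref{eq:x} holds for $n=1,2$. For such a tuple, define $a_3,a_4,\dots$ by \eqref{eq:a}, and put
\[
\Delta=h(a_1)+h(a_2)+\delta(x_0,x_2)+\delta(x_1,x_3).
\]

\begin{prop}\label{prop:inequality}
There is a positive integer $C_0$ such that every admissible tuple with $a_n\neq0$ for all $n\ge1$ satisfies
\[
h(x_0)\le\lambda h(x_1)+C_0(\Delta+1).
\]
\end{prop}
\begin{proof}
Put $D=\Delta+1$. All implied constants in this proof are absolute. Continue the sequence $(x_n)$ by \eqref{eq:x} up to the first index $m\ge3$ with $x_m\in\{0,\pm1\}$, and let $m=\infty$ if there is none. Write $h_n=h(x_n)$, and write $\delta_n=\delta(x_{n-1},x_{n+1})$ for $1\le n<m$.

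Each $a_n$ is a combination of $a_1$ and $a_2$ with integer coefficients of size at most $3^n$, so $h(a_n)=O(nD)$. For $2\le n<m$, apply Lemma~\ref{lem:local} to $a_{n-1},a_n,a_{n+1}$ and $x_{n-2},\dots,x_{n+1}$ at every place. Since $\sum_vd_v\log W_v=O(nD)$, we get
\begin{align*}
\delta_{n+1}&\le\delta_{n-1}+O(nD)&&\text{if }n+1<m,\\
h_n&\le\delta_{n-1}+O(nD)&&\text{if }n+1=m.
\end{align*}
Hence $\delta_n=O(n^2D)$ for $1\le n<m$, and $h_{m-1}=O(m^2D)$ if $m$ is finite.

By \eqref{eq:x}, we have $h(x_{n-1}+x_{n+1})\le3h_n+O(nD)$. Lemma~\ref{lem:sum} now gives
\[
h_{n-1}+h_{n+1}\le3h_n+O(n^2D)\qquad(1\le n<m).
\]
In terms of $u_n=h_n-\lambda h_{n+1}$, this says $u_{n-1}\le\lambda^{-1}u_n+O(n^2D)$. Because $\sum n^2\lambda^{-n}$ converges, we obtain
\[
u_0\le\lambda^{-n}u_n+O(D)\qquad(0\le n<m).
\]
We must show $u_0\le O(D)$. If $m$ is finite, take $n=m-1$ and use $u_{m-1}\le h_{m-1}=O(m^2D)$. If $m=\infty$ and some $u_n\le0$, take that $n$. Otherwise $(h_n)$ is decreasing, so $u_n\le h_0$ for all $n$, and we let $n\to\infty$.
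\end{proof}

\subsection{Solutions which violate the inequality}
Define $b_0=0$, $b_1=1$ and $b_{j+1}=3b_j-b_{j-1}$. These are the Fibonacci numbers of even index, and
\begin{equation}\label{eq:b}
b_j=\frac{\lambda^j-\lambda^{-j}}{\lambda-\lambda^{-1}},\qquad b_{j+1}-\lambda b_j=\lambda^{-j}>0.
\end{equation}

\begin{prop}\label{prop:special}
Fix $j\ge2$. For every sufficiently large integer $t$, there is an admissible tuple of rational numbers with $(a_1,a_2)=(b_j,b_{j-1})$ and
\[
h(x_0)=b_{j+1}\log t+O(1),\qquad h(x_1)=b_j\log t+O(1),\qquad\Delta=O(1).
\]
The implied constants depend only on $j$.
\end{prop}
\begin{proof}
In $\QQ(T)$, put $y_0=0$, $y_1=T$ and $y_{k+1}=b_kR(y_k)-y_{k-1}$. We show by induction on $k\ge1$ that $y_{k-1}$ and $y_{k+1}$ have no common pole on $\PP^1$, and that $\deg y_{k+1}=b_{k+1}$. In particular, $y_{k+1}$ is nonconstant and the recursion can continue.

The claim about poles is trivial for $k=1$. For $k=2$, the only pole of $y_1$ is $\infty$. There $y_2=3/T+O(T^{-3})$, so $y_3=3R(y_2)-T=O(1/T)$. For $k\ge3$, apply Lemma~\ref{lem:local} to $b_{k-2},b_{k-1},b_k$ and $y_{k-3},\dots,y_{k+1}$, using the absolute values on $\Qbar(T)$ attached to points of $\PP^1$. For these $W=1$, so a common pole of $y_{k-1}$ and $y_{k+1}$ would also be one of $y_{k-3}$ and $y_{k-1}$. This proves the claim about poles. It follows that
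\[
\deg y_{k-1}+\deg y_{k+1}=\deg(b_kR(y_k))=3\deg y_k,
\]
which completes the induction.

Now take $x_n=y_{j+1-n}(t)$ for $0\le n\le3$. This tuple is admissible for large $t$, and $h(y_k(t))=b_k\log t+O(1)$. As there are no common poles, the morphism $(1:y_{k-1}:y_{k+1})$ has degree $b_{k-1}+b_{k+1}$. Hence $\delta(y_{k-1}(t),y_{k+1}(t))=O(1)$.
\end{proof}

\section{Existential formulas and totally real integers}\label{sec:real}

We next express the failure of Proposition~\ref{prop:inequality} existentially. A \emph{height form} is a function $\Lambda(\bx)=\sum_kn_kh(\bx_k)$, where the $n_k$ are integers and the $\bx_k$ are subtuples of $\bx$. For example, $\Delta$ is a height form.

\begin{lemma}\label{lem:forms}
Let $\Lambda$ be a height form and let $C\in\RR$. There are $C'\in\RR$ and an existential formula $[\Lambda\ge C]$, with variables $\bx$ in the fraction field, such that the following are true.
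\begin{enumerate}[(a)]
\item If $\bx$ is rational and $\Lambda(\bx)\ge C'$, then $[\Lambda\ge C]$ holds in $\ZZ$.
\item If $[\Lambda\ge C]$ holds in $\Ztr$, then $\Lambda(\bx)\ge C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $H$ a \emph{size} of $(x_1,\dots,x_r)$ if $H=p_0^2+\dots+p_r^2$, where $p_0,\dots,p_r$ generate the unit ideal, $p_0\ne0$ and $x_l=p_l/p_0$. This is an existential condition, and every rational tuple has a size in $\ZZ$. In $\Ztr$, it implies $h(x_1,\dots,x_r)=\int\log\max_l|\sigma p_l|\,d\sigma$, and hence
\[
0\le\nu(H)-2h(x_1,\dots,x_r)\le\log(r+1).
\]
So there is a constant $c$ with $|\sum n_k\nu(H_k)-2\Lambda(\bx)|\le c$ for all sizes $H_k$ of the $\bx_k$. Choose a positive integer $N$ with $\log N\ge2C+c$. The formula says that there are sizes $H_k$ with
\[
N\prod_{n_k<0}H_k^{-n_k}\preceq\prod_{n_k>0}H_k^{n_k}.
\]
In $\Ztr$ this implies $\sum n_k\nu(H_k)\ge\log N$, and in $\ZZ$ it is equivalent to that inequality. Take $C'=(\log N+c)/2$.
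\end{proof}

Height forms have integer coefficients, whereas $\lambda$ is irrational. We bridge this gap with the positivity of the canonical height on an elliptic curve.

\begin{prop}\label{prop:fib}
There is an existential formula $\Fib(a)$ such that $\Fib(b_j)$ holds in $\ZZ$ for all $j\ge2$, and every $a$ satisfying $\Fib(a)$ in $\Ztr$ lies in $\ZZ$.
\end{prop}
\begin{proof}
Let $E$ be the curve $Y^2=X^3-2$, on which $G=(3,5)$ has infinite order. For an affine point $P$, write $h(P)$ for the height of its $X$-coordinate. The canonical height $\hat h$ is a positive semidefinite quadratic form on $E(\Qbar)\otimes\RR$, and we normalize it so that $h-\hat h$ is bounded; see \cite[\S B.5]{HS00}. For affine points $P,Q$ with distinct $X$-coordinates, put
\[
\alpha=h(P+Q)-h(Q),\qquad\beta=h(P)-h(P-Q).
\]
Expanding the quadratic form and using $\lambda=\varphi^2=\varphi+1$, we find
\[
\hat h(P+Q)-\hat h(Q)-\lambda\big(\hat h(P)-\hat h(P-Q)\big)=\hat h(P-\varphi Q).
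\]
Thus, there is a constant $C_1$ with
\begin{equation}\label{eq:elliptic}
|\alpha-\lambda\beta-\hat h(P-\varphi Q)|\le C_1.
\end{equation}

Let $\Fib(a_1)$ assert that over the fraction field there are an admissible tuple $(a_1,a_2,x_0,\dots,x_3)$ and points $P,Q$ as above such that
\[
a_1^2-3a_1a_2+a_2^2=1,\qquad[\beta-h(x_1)\ge0],\qquad[h(x_0)-\alpha-C_0\Delta\ge C_0+C_1+1].
\]
The $X$-coordinates of $P\pm Q$ are included as variables, subject to the addition law.

Suppose that $\Fib(a_1)$ holds in $\Ztr$. By \eqref{eq:elliptic}, we have $\alpha+C_1\ge\lambda\beta\ge\lambda h(x_1)$, and so $h(x_0)>\lambda h(x_1)+C_0(\Delta+1)$. Proposition~\ref{prop:inequality} shows that $a_n=0$ for some $n\ge1$. The quantity $a_k^2-3a_ka_{k+1}+a_{k+1}^2$ is independent of $k$, so $a_{n+1}=\pm1$. Running \eqref{eq:a} backwards gives $a_1\in\ZZ$.

Conversely, fix $j\ge2$ and take the tuple of Proposition~\ref{prop:special} with $t$ large. It satisfies $a_1^2-3a_1a_2+a_2^2=1$. For an integer $q\ge2$, put $Q=qG$ and $P=\lfloor\varphi q\rfloor G$. Then
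\[
\beta=\sqrt5\,\hat h(G)q^2+O(q),\qquad\alpha=\lambda\beta+O(1),
\]
the latter by \eqref{eq:elliptic}. Let $q$ be least such that $\beta-h(x_1)$ is at least the constant $C'$ attached to $[\beta-h(x_1)\ge0]$ by Lemma~\ref{lem:forms}. Then $\beta=h(x_1)+O(\sqrt{\log t})$. By \eqref{eq:b},
\[
h(x_0)-\alpha-C_0\Delta=\lambda^{-j}\log t+O(\sqrt{\log t}),
\]
which tends to infinity with $t$. Hence $\Fib(b_j)$ holds in $\ZZ$.
\end{proof}

\begin{theorem}\label{thm:real}
There is an existential formula $\Int(x)$ which holds in $\ZZ$ for every integer $x$, and which holds in $\Ztr$ only when $x\in\ZZ$.
\end{theorem}
\begin{proof}
Let $\Int(x)$ be the formula
\[
\exists q,a,a',z\ \big(\Fib(q)\wedge\Fib(a)\wedge\Fib(a')\wedge a\neq0\wedge a'=a(x+qz)\wedge4x^2+1\preceq q^2\big).
\]
Suppose that it holds in $\Ztr$, and let $\tau\in\Gal(\Qbar/\QQ)$. Both $q$ and $x+qz=a'/a$ are rational, so $(x-\tau x)/q=\tau z-z$ is an algebraic integer. All conjugates of $x$ have absolute value less than $|q|/2$, so all conjugates of this algebraic integer have absolute value less than $1$. It is therefore zero. Thus, $x\in\ZZ$.

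Now let $x\in\ZZ$. Choose $q=b_j>2|x|$ with $j\ge2$, a positive integer $n\equiv x\bmod q$, and $k\ge2$ with $\lambda^k\equiv1\bmod q\ZZ[\lambda]$. Then
\[
\frac{b_{kn}}{b_k}=\sum_{l=0}^{n-1}\lambda^{k(n-1-2l)}
\]
is a rational integer congruent to $n$ modulo $q$. Take $a=b_k$ and $a'=b_{kn}$.
\end{proof}

\section{Defining the integers in general}\label{sec:general}

All witnesses needed in Theorem~\ref{thm:real} are rational integers. So it remains to define some set between $\ZZ$ and $\Ztr$.

\subsection{Subrings of \texorpdfstring{$\Qtr(i)$}{Qtr(i)}}
Complex conjugation $y\mapsto\bar y$ on $\Qtr(i)$ commutes with all embeddings in $\CC$. The following is a variant of the unit group arguments in \cite{Springer24,Springer26}; compare also \cite{Denef80,MRS22}.

\begin{prop}\label{prop:CM}
There is an existential formula $\Real_0(x)$ which holds in $\ZZ$ for every integer $x$, and which holds in $\OO_{\Qtr(i)}$ only when $x$ is totally real.
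\end{prop}
\begin{proof}
First, suppose that $y\in\OO_{\Qtr(i)}$ satisfies $y\equiv1\bmod3$ and $\bar y\mid y$. Then $(y/\bar y-1)/3$ is an algebraic integer whose conjugates have absolute value at most $2/3$. Hence $y=\bar y$.

Let $V(t)$ be the formula $\exists s\ (s^2-2t^2=1\wedge3\mid s-1\wedge3\mid t)$. If $V(t)$ holds, then the first paragraph applies to the units $s\pm t\sqrt2$, so $t$ is totally real. Writing $y=1+3x$, let $\Real_0(x)$ say that there are $t\neq0$ and $t'$ satisfying $V$ for which the ideals $(t^2,t')$ and $(ty)$ are equal. This is existential. If it holds in $\OO_{\Qtr(i)}$, then the ideal $(y)$ is stable under conjugation, so $y$ and $x$ are totally real.

Given $x\in\ZZ$, choose a positive power $s+t\sqrt2$ of $3+2\sqrt2$ which is $1$ modulo $3y$, and put $s'+t'\sqrt2=(s+t\sqrt2)^{|y|}$. Then $t'\equiv|y|s^{|y|-1}t\bmod t^2$. Since $y\mid t$ and $\gcd(s,t)=1$, we get $(t^2,t')=(ty)$.
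\end{proof}

\subsection{Deploying the method of Runge}\label{subsec:runge}
For the rest of the paper, fix a finite extension $M$ of $\Qtr$. After enlarging it, we may assume that $M=\Qtr F$, where $F$ is a Galois number field containing $i$ and $\sqrt2$. Put $\Gamma=\Gal(M/\Qtr)$, which embeds in $\Gal(F/\QQ)$. Each embedding $\sigma$ determines an element $c_\sigma\in\Gamma$ by
\[
\sigma(c_\sigma x)=\overline{\sigma x}\qquad(x\in M).
\]
Thus, $\sigma x$ is real exactly when $c_\sigma x=x$. For $c\in\Gamma$, let $\Sigma_c=\{\sigma:c_\sigma=c\}$.

\begin{lemma}\label{lem:runge}
For every $\epsilon>0$ there are integers $n,N\ge1$ and a constant $C$ with the following property. Suppose that $x\in M$ and that $(kx+l)^2+j$ is a square in $M$ for all $1\le j\le n$ and $1\le k,l\le N$. If $c\in\Gamma$ and $cx\neq x$, then
\[
\int_{\Sigma_c}\log^+|\sigma x|\,d\sigma\le\epsilon h(x)+C.
\]
\end{lemma}
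\begin{proof}
Choose positive integers $n$ and $T$ with $n/T\le\epsilon$ and $T^2<2^n$. For $1\le j\le n$, let $\eta_j(U)\in\QQ[[U]]$ be the square root of $1+jU$ with constant term $1$. There is a nonzero polynomial
\[
\Phi\in\ZZ[Y_1,\dots,Y_n,Y_1',\dots,Y_n'],
\]
of degree at most $1$ in each variable, such that for every $s\in\{\pm1\}^n$ the power series
\begin{equation}\label{eq:series}
\Phi\big(s_1\eta_1(U),\dots,s_n\eta_n(U),\,s_1\eta_1(U'),\dots,s_n\eta_n(U')\big)
\end{equation}
has no terms of total degree less than $T$. Indeed, we are imposing at most $2^nT^2$ homogeneous linear conditions on $4^n$ coefficients.

The product of the polynomials obtained from $\Phi$ by all $4^n$ sign changes of the variables is a polynomial in the $Y_j^2$ and $Y_j'^2$. Substituting $1+jU$ and $1+jU'$ for these squares gives $\Psi\in\ZZ[U,U']$. The $2n$ elements $1+jU$ and $1+jU'$ are independent modulo squares in $\QQ(U,U')$, so the $4^n$ products of their square roots are linearly independent. Hence $\Psi\neq0$. Choose $e$ so that $\Psi^*(X,X')=(XX')^e\Psi(X^{-2},X'^{-2})$ is a polynomial divisible by $XX'$, and let $N>\deg\Psi^*$.

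Now let $x$ and $c$ be as in the statement. Implied constants below are independent of both. Since $cx\neq x$, the linear map $(k,l)\mapsto(kx+l,\,k\,cx+l)$ is invertible. So $\Psi^*(kx+l,\,k\,cx+l)$ is a nonzero polynomial in $k,l$ of degree less than $N$, and it is nonzero for some integers $1\le k,l\le N$. For this choice, put $z=kx+l$. Then $z\ne0$ and $\Psi(z^{-2},(cz)^{-2})\neq0$. By hypothesis, there are $y_j\in M$ with $y_j^2=1+jz^{-2}$. The number
\[
\gamma=\Phi(y_1,\dots,y_n,cy_1,\dots,cy_n)
\]
is one of the factors of $\Psi(z^{-2},(cz)^{-2})$, so it is nonzero. We have $h(y_j)\le h(x)+O(1)$, and so $h(\gamma)\le2n\,h(x)+O(1)$ by \eqref{eq:poly}.

Let $\sigma\in\Sigma_c$ and $u=(\sigma z)^{-2}$. If $|u|\le1/(2n)$, then $\sigma y_j=s_j\eta_j(u)$ for some signs $s_j$. Taking complex conjugates gives $\sigma(cy_j)=s_j\eta_j(\bar u)$ with the \emph{same} signs. So $\sigma\gamma$ is the value of a series \eqref{eq:series} at $(u,\bar u)$, and $|\sigma\gamma|=O(|u|^T)$. It follows that
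\[
\log^+\frac1{|\sigma\gamma|}\ge2T\log^+|\sigma x|-O(1).
\]
This also holds when $|u|>1/(2n)$, as $\sigma x$ is then bounded. Integrate over $\Sigma_c$, apply \eqref{eq:liouville}, and divide by $2T$.
\end{proof}

\begin{corollary}\label{cor:runge}
For every $r\ge1$ and $\epsilon>0$ there are an existential formula $\Sq_\epsilon(z_1,\dots,z_r)$ and a constant $C$ such that the following are true.
\begin{enumerate}[(a)]
\item If $A$ satisfies (II), then $\Sq_\epsilon(\bz)$ holds in $A$ for every $\bz\in\ZZ^r$.
\item If $\Sq_\epsilon(\bz)$ holds in $\OO_M$, then $\displaystyle\int_{\sigma\bz\notin\RR^r}\log\|\sigma\bz\|\,d\sigma\le\epsilon h(\bz)+C$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $n,N$ from Lemma~\ref{lem:runge} for $\epsilon/(r|\Gamma|)$. The formula says that $(kx+l)^2+j$ is a square in the fraction field for all $1\le j\le n$ and $1\le k,l\le N$, whenever $x$ is a coordinate of $\bz$ or a sum of two coordinates. Then (a) is clear.

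For (b), the domain of integration is the union of the $\Sigma_c$ with $c\bz\neq\bz$. Fix such a $c$, and say that it moves $z_1$. For each $k$, let $z_k^*=z_k$ if $c$ moves $z_k$, and let $z_k^*=z_1+z_k$ otherwise. Then $c$ moves every $z_k^*$, and
\[
\log\|\sigma\bz\|\le\log2+\sum_k\log^+|\sigma z_k^*|,\qquad h(z_k^*)\le h(\bz)+\log2.
\]
Apply Lemma~\ref{lem:runge} to each $z_k^*$, and sum over $k$ and $c$.
\end{proof}

\subsection{Pisot numbers and total reality}

\begin{prop}\label{prop:pisot}
There is an existential formula $\Real_M(x)$ which holds for every integer $x$ in every ring $A\subseteq\OO_M$ satisfying (II), and which holds in $\OO_M$ only when $x$ is totally real.
\end{prop}
\begin{proof}
Let $F_0\subset F$ be the fixed field of one complex conjugation. It has a real place and contains $\sqrt2$. By Dirichlet's unit theorem, there is $\theta\in\OO_{F_0}^\times$ of absolute value greater than $1$ at this place and less than $1$ at all other archimedean places. Then $F_0=\QQ(\theta)$. The minimal polynomial $p$ of $\theta$, say of degree $d$, has one real root $\vartheta$ with $|\vartheta|>1$, and its other complex roots lie in the open unit disc.

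For each embedding $\sigma$, let $\theta_\sigma\in F$ be the root of $p$ with $\sigma\theta_\sigma=\vartheta$. The element $c_\sigma$ fixes $\theta_\sigma$ and moves $i$, so it restricts to the nontrivial automorphism of the quadratic extension $F/\QQ(\theta_\sigma)$. Therefore,
\begin{equation}\label{eq:type}
\theta_\sigma=\theta_\tau\ \Longrightarrow\ c_\sigma=c_\tau.
\end{equation}

We now construct the formula. For $\by=(y_0,\dots,y_{d-1})$, write $\by(X)=\sum y_lX^l$. Let $\by_k\in\ZZ^d$ be the vector with $\by_k(\theta)=\theta^k$. These vectors are distinct and $\|\by_k\|=O(|\vartheta|^k)$, while $\by_k(\xi)=\xi^k$ decays exponentially at each complex root $\xi\neq\vartheta$ of $p$. So there is an integer $e\ge1$ such that, for all large $k$, the vector $\by_k$ lies in
\[
\Omega=\{\by\in\RR^d:|\by(\xi)|\le\|\by\|^{-1/e}\text{ for every complex root }\xi\neq\vartheta\text{ of }p\}.
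\]
This set is definable in the real field without parameters. By the Tarski--Seidenberg theorem, it is a finite union of sets cut out by conditions $P=0$ and $P>0$ with $P\in\ZZ[Y_0,\dots,Y_{d-1}]$. One of these sets contains infinitely many $\by_k$. Replace each condition $P=0$ by $\pm P\ge0$ and each $P>0$ by $P-1\ge0$. We obtain integer polynomials $P_1,\dots,P_s$ such that the set $\{P_1\ge0,\dots,P_s\ge0\}$ lies in $\Omega$ and contains infinitely many $\by_k$.

For a positive integer $B$, consider the following system in $\bz=(x,\by,\bw)$, a tuple of length $r=1+d+4(s+1)$:
\begin{equation}\label{eq:system}
\sum_{l=0}^{d-1}y_l^2=B+x^2+\sum_{l=1}^4w_{0l}^2,\qquad P_j(\by)=\sum_{l=1}^4w_{jl}^2\quad(1\le j\le s),\qquad\prod_{p(\xi)=0}\by(\xi)\neq0.
\end{equation}
The last product is a polynomial in $\by$ over $\ZZ$. For every $x\in\ZZ$ the system has an integer solution, with $\by$ a suitably large $\by_k$. For a real solution, we have $\by\in\Omega$, and the equations bound $x$ and $\bw$ polynomially in $\|\by\|$. Hence there are constants $0<\kappa\le1$ and $C_2\ge0$, independent of $B$, such that every real solution satisfies
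\begin{equation}\label{eq:small}
\log|\by(\xi)|\le-\kappa\log\|\bz\|+C_2\qquad\text{for all complex roots }\xi\neq\vartheta\text{ of }p.
\end{equation}
Let $\Real_M(x)$ say that \eqref{eq:system} has a solution $\bz=(x,\by,\bw)$ satisfying $\Sq_{\kappa/4}(\bz)$. For any $B$, this holds for all integers in every ring satisfying (II).

It remains to choose $B$. Suppose that $\bz$ is such a solution in $\OO_M$, and that $\tau\bz\notin\RR^r$ for some embedding $\tau$. Consider the nonzero algebraic integer $\gamma=\by(\theta_\tau)$. If $\sigma\bz$ is real, then $c_\sigma\neq c_\tau$, so $\sigma\theta_\tau\neq\vartheta$ by \eqref{eq:type}. In this case \eqref{eq:small} gives
\[
\log|\sigma\gamma|\le-\kappa\log\|\sigma\bz\|+C_2.
\]
For all other $\sigma$, we use the trivial bound $\log|\sigma\gamma|\le\log\|\sigma\bz\|+O(1)$. Write $h'$ for the integral in Corollary~\ref{cor:runge}(b). Then
\[
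0\le\nu(\gamma)\le-\kappa\big(h(\bz)-h'\big)+h'+O(1)\le-\kappa h(\bz)+2h'+O(1)\le-\frac\kappa2h(\bz)+O(1).
\]
Thus, $h(\bz)\le C_3$ for a constant $C_3$ independent of $\bz$ and $B$. On the other hand, the first equation of \eqref{eq:system} gives $r\|\sigma\bz\|^2\ge B$ for every $\sigma$, so $h(\bz)\ge\frac12\log(B/r)$. Fix $B>r\exp(2C_3)$. Then no such $\tau$ exists, so $\bz$, and in particular $x$, is totally real.
\end{proof}

\begin{theorem}\label{thm:Z}
There is one existential formula which defines $\ZZ$ in every ring satisfying (I). There is one existential formula which defines $\ZZ$ in every ring $A\subseteq\OO_M$ satisfying (II).
\end{theorem}
\begin{proof}
Let $\Real$ be $\Real_0$ in the first case and $\Real_M$ in the second. In $A$, it defines a set between $\ZZ$ and $\Ztr$. Write $\Int(x)$ as $\exists\bw\ \phi(x,\bw)$ with $\phi$ quantifier-free. By Theorem~\ref{thm:real}, the formula
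\[
\exists\bw\ \Big(\phi(x,\bw)\wedge\Real(x)\wedge\bigwedge_k\Real(w_k)\Big)
\]
defines $\ZZ$ in $A$.
\end{proof}

\begin{remark}
In (II), it is enough that $L(\sqrt2,\sqrt3,\sqrt5,\dots)$ has finite degree over $L$, if we let the formula depend on $L$. Indeed, the positive integers then meet finitely many square classes of $L$, represented by positive integers $m_1,\dots,m_k$. In Corollary~\ref{cor:runge}, replace ``a square'' by ``a square times one of $m_1,\dots,m_k$''. Such an element is still a square in $M$.
\end{remark}

\section{Following Davis, Putnam, Robinson and Matiyasevich}\label{sec:listable}

To pass from $\ZZ$ to all listable sets, we must verify polynomial relations of unbounded degree with a fixed formula. As in Denef's work on $\ZZ[T]$ \cite{Denef78}, we verify them modulo a large element. This requires a way to bound heights by divisibility, which again comes from complex conjugation. We keep the notation of Section~\ref{subsec:runge}.

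\begin{lemma}\label{lem:bound}
There are a nonconstant monic polynomial $f\in\ZZ[X]$ and a positive integer $C$ such that $h(x)\le\nu(f(x))+C$ for every $x\in\OO_M$ with $f(x)\neq0$, and $h(x)\le C$ for every root $x$ of $f$.
\end{lemma}
\begin{proof}
Let $n=3|\Gamma|+1$, let $f_0(X)=\prod_{a,b=1}^n(X-a-bi)$, and let $f=f_0\bar f_0$. Suppose $f(x)\neq0$, and put $\rho_a(\sigma)=\min_b|\sigma(x-a-bi)|$. At most one of the $n^2$ numbers $\sigma(x-a-bi)$ has absolute value less than $1/2$, so
\[
\log|\sigma f_0(x)|\ge n^2\log^+|\sigma x|-\sum_{a=1}^n\log^+\frac1{\rho_a(\sigma)}-O(1).
\]
Fix $c\in\Gamma$. For $\sigma\in\Sigma_c$, taking real parts gives $|\sigma(x+cx-2a)|\le2\rho_a(\sigma)$. If $x+cx\neq2a$, then \eqref{eq:liouville} shows that the integral of $\log^+(1/\rho_a)$ over $\Sigma_c$ is at most $2h(x)+O(1)$. This covers all but at most one value of $a$. For the remaining value, applying \eqref{eq:liouville} to each $x-a-bi$ bounds the integral by $nh(x)+O(1)$. Summing over $a$ and $c$, we get
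\[
\nu(f(x))\ge\nu(f_0(x))\ge(n^2-3n|\Gamma|)h(x)-O(1)\ge h(x)-O(1).
\]
Enlarge the constant to cover the roots of $f$.
\end{proof}

\begin{theorem}\label{thm:listable}
Let $S\subseteq\Qbar^n$ be listable and Galois-stable. There is an existential formula in the language of rings with a predicate for $\ZZ$ which defines $S\cap A^n$ in every subring $A$ of $\OO_M$. Consequently, Theorem~\ref{thm:listable_intro} holds.
\end{theorem}
\begin{proof}
A \emph{code} is a tuple $(D,g_0,\dots,g_n)$, where $D$ is a positive integer, $g_j\in\ZZ[X]$, and $g_0$ is monic and irreducible. It describes the Galois orbit consisting of the points $(g_1(\theta)/D,\dots,g_n(\theta)/D)$ with $g_0(\theta)=0$. The codes of orbits contained in $S$ form a listable set.

Take $f$ and $C$ from Lemma~\ref{lem:bound}. To simplify notation, put $x_0=0$. Given a code and an integer $m\ge1$, we can use \eqref{eq:poly} to compute a positive integer $q$ such that
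\begin{equation}\label{eq:q}
h(Dx_j-g_j(\theta))<\log q-\log(2m)-2C\qquad(0\le j\le n)
\end{equation}
whenever $\theta,x_1,\dots,x_n$ all have height at most $\log m+C$. Let $r_j\in\ZZ[X]$ be the remainder of $g_j$ on division by $f(X-q)$. Each $r_j$ is given by $\deg f$ integers. Let $\mathcal W$ be the set of tuples $(m,q,D,r_0,\dots,r_n)$ obtained in this way from all $m\ge1$ and all codes of orbits in $S$. This is a listable set of integer tuples of fixed length. By \cite{DPR61,Mat70}, it is existentially definable in $\ZZ$.

Our formula in $x_1,\dots,x_n$ says that there are $(m,q,D,r_0,\dots,r_n)\in\mathcal W$ and $\theta\in A$ such that:
\begin{enumerate}[(i)]
\item for each $z\in\{\theta,x_1,\dots,x_n\}$, either $f(z)=0$ or $f(z)\mid m$;
\item $f(\theta-q)\mid Dx_j-r_j(\theta)$ for $0\le j\le n$.
\end{enumerate}
Note that (ii) is unchanged if $r_j$ is replaced by $g_j$.

Let $\bx\in S\cap A^n$. Choose $\theta\in\ZZ[\bx]$ generating $\QQ(\bx)$, and a code with $g_j(\theta)=Dx_j$ for $0\le j\le n$. Then (i) holds for a suitable $m$, and (ii) holds for the resulting element of $\mathcal W$.

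Conversely, suppose that the formula holds, and take a code which gives rise to the element of $\mathcal W$. By (i), \eqref{eq:divides} and Lemma~\ref{lem:bound}, the numbers $\theta,x_1,\dots,x_n$ have height at most $\log m+C$. If $\gamma=Dx_j-g_j(\theta)$ were nonzero for some $j$, then (ii) would give $f(\theta-q)\neq0$ and
\[
h(\gamma)\ge\nu(f(\theta-q))\ge h(\theta-q)-C\ge\log q-\log2-h(\theta)-C,
\]
contradicting \eqref{eq:q}. So $g_0(\theta)=0$ and $x_j=g_j(\theta)/D$ for $1\le j\le n$. Hence $\bx\in S$.

Theorem~\ref{thm:listable_intro} follows on replacing the predicate for $\ZZ$ by the formulas of Theorem~\ref{thm:Z}.
\end{proof}

\begin{corollary}\label{cor:DPRM}
Let $L\subseteq\Qbar$ be a listable field which is Galois over a number field, and suppose that $\OO_L$ satisfies (I) or (II). A set $S\subseteq\OO_L^n$ is Diophantine over $\OO_L$ if and only if it is listable and stable under an open subgroup of $\Gal(\Qbar/\QQ)$.
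\end{corollary}
\begin{proof}
Let $L$ be Galois over the number field $K$. A Diophantine set is listable because $\OO_L$ is. It is stable under the automorphisms which fix $K$ and the coefficients of a defining polynomial.

Conversely, let $S$ be listable and stable under an open subgroup. Then $S$ is stable under an open subgroup of $\Gal(L/K)$, which we write as $\Gal(L/\QQ(\gamma))$ with $\gamma\in\OO_L$. Let $S'\subseteq\Qbar^{n+1}$ be the union of the Galois conjugates of $\{\gamma\}\times S$. This set is listable and Galois-stable, and $(\gamma,\bx)\in S'$ if and only if $\bx\in S$. Apply Theorem~\ref{thm:listable_intro} and Lemma~\ref{lem:one_equation} to $S'$, and substitute $\gamma$ for the first variable.
\end{proof}

The hypotheses of Corollary~\ref{cor:DPRM} hold for $K\Qab$ and $K\Qtr$ when $K$ is any number field, and for $K^{\operatorname{ab}}$ when $K$ is a totally real number field. In particular, this proves Theorem~\ref{thm:main}(b). Part (a) is Theorem~\ref{thm:listable_intro} for $S=\ZZ$ and $S=\Qbar\setminus\ZZ$, combined with the unsolvability of Hilbert's tenth problem over $\ZZ$.

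\end{document}
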